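\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{exmp*}{Example}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\GL}{GL}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Automatic continuity for actions on second countable spaces]{Automatic continuity for actions of homeomorphism groups on second countable spaces}
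\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every action by homeomorphisms of the homeomorphism group of a closed manifold $M$ on a second countable space is jointly continuous. This extends Mann's automatic continuity theorem from separable groups to spaces, such as Hilbert space or the irrationals, that are not locally compact. As applications, the compact-open topology is the only Polish topology on $\Homeo(M)$ invariant under left translations, and $\Homeo_0(M)$ has no nontrivial linear representation on a separable reflexive Banach space and no nontrivial action by diffeomorphisms on a separable Hilbert manifold.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed topological manifold of dimension $m \geq 1$. Give $\Homeo(M)$ the compact-open topology, and let $\Homeo_0(M)$ be its identity component. In this paper, an \emph{action} of a group $G$ on a space $X$ is any abstract homomorphism $G \to \Homeo(X)$. It is \emph{continuous} if the map $G \times X \to X$ is.

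The first problem in the study of actions of $\Homeo(M)$ is to decide whether they must be continuous. This is known when $X$ is a manifold or a compact metric space, and for isometric actions on separable metric spaces. But $\Homeo(M)$ also acts on function spaces, spaces of embeddings and their subspaces, which are far from locally compact and need not carry an invariant metric. We solve the problem for all second countable spaces, with no separation axiom or measurability hypothesis.

\begin{thm}\label{thm:main}
Every action of $\Homeo_0(M)$ or $\Homeo(M)$ on a second countable topological space is continuous.
\end{thm}

The method also gives control of moduli of continuity. One consequence is the following.

\begin{thm}\label{thm:linear}
If $E$ is a separable reflexive Banach space, every homomorphism from $\Homeo_0(M)$ to the group $\GL(E)$ of bounded invertible operators is trivial. So is every action of $\Homeo_0(M)$ by $C^1$ diffeomorphisms on a separable, metrizable Hilbert manifold.
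\end{thm}

\subsection{Background and earlier work}
A topological group has \emph{automatic continuity} if all its homomorphisms to separable topological groups are continuous. Kechris and Rosendal \cite{KR} proved this for Polish groups with ample generics, and asked whether actions of such groups on arbitrary Polish spaces are continuous as well. Theorem \ref{thm:main} answers the corresponding question for homeomorphism groups of closed manifolds. For these groups, automatic continuity is due to Rosendal and Solecki \cite{RS} in dimension one, Rosendal \cite{Rosendal} in dimension two, and Mann \cite{Mann} in general. Rosendal and Suarez \cite{RSu} later simplified the proof.

These results apply to an action on $X$ when it factors through a separable topological group acting continuously on $X$. If $X$ is locally compact, separable and metrizable, then $\Homeo(X)$ is such a group. For other spaces there may be no natural candidate. The homeomorphism group of the irrationals has no Polish group topology \cite{Rosendal05}, and van Mill \cite{vanMill} constructed a homogeneous Polish space on which no separable metrizable topological group acts transitively. For general Polish $X$, continuity is known under the additional assumption that the action is Borel; see \cite[Corollary 3.3.5]{RChen}.

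Theorem \ref{thm:linear} has two precursors. Megrelishvili \cite{Meg} showed that $\Homeo_+[0,1]$ has no nontrivial strongly continuous \emph{isometric} representation on a reflexive space. Mann \cite{Mann} showed that $\Homeo_0(M)$ has no nontrivial $C^1$ action on a \emph{finite dimensional} manifold.

\subsection{Results}
Applying Theorem \ref{thm:main} to the left translation action on a second countable group recovers automatic continuity for closed manifolds. The hypothesis on the space cannot be relaxed very much.

\begin{exmp*}
Replace each point of $S^1$ by a left copy and a right copy, and give the result its circular order topology. This space is compact, Hausdorff, separable and first countable, and $\Homeo_0(S^1)$ acts on it nontrivially. The space is totally disconnected, so the action is not continuous.
\end{exmp*}

\para{Application I: Invariant topologies}
The first application concerns topologies for which multiplication is only assumed continuous on one side.

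\begin{cor}\label{cor:topology}
Every second countable topology on $\Homeo(M)$ that is invariant under left translations is coarser than the compact-open topology. If it is Polish, the two are equal.
\end{cor}

\para{Application II: Orbits in finite dimensional spaces}
Chen and Mann \cite{CM} classified the orbits of actions on finite dimensional CW complexes. With Theorem \ref{thm:main}, their description of subgroups of finite codimension applies in the following setting. Here $\Conf_n(M)$ is the space of $n$-point subsets of $M$.

\begin{cor}\label{cor:orbits}
Suppose $M$ is connected and $\Homeo_0(M)$ acts on a separable metrizable space $X$ of finite covering dimension. Then each orbit that is not a point is a continuous injective image of a cover of some $\Conf_n(M)$, $n \geq 1$. In particular, the action is trivial if $\dim X < \dim M$.
\end{cor}

\para{Application III: Nonsmoothing in infinite dimensions}
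A map of metric spaces is a \emph{uniform embedding} if it is injective and both it and its inverse are uniformly continuous. Theorem \ref{thm:linear} is a special case of the next result.

\begin{thm}\label{thm:holder}
Let $X$ be a separable metric space in which each point has a neighborhood that embeds uniformly in a reflexive Banach space. Then every action of $\Homeo_0(M)$ on $X$ by locally H\"older homeomorphisms is trivial.
\end{thm}

The H\"older exponent and constant may depend on the group element and on the point. The action on $M$ shows that some regularity is needed, and the isometric action on $C(M)$ shows that reflexivity cannot be dropped. We do not treat manifolds with boundary or diffeomorphism groups in this paper.

\para{Idea of the proof}
The proofs in \cite{RS, Rosendal, Mann} fix a small identity neighborhood $W$ in the target group, and show that an identity neighborhood of $\Homeo(M)$ maps into a bounded power of $W$. Without a target group, how small one factor of a product must be depends on the modulus of continuity of the next. As the same element appears twice in a commutator, these choices become circular.

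We work instead with sequences $f_n \to \id$, and treat all scales at once. After fragmentation, $f_n$ is supported on many tiny balls. These balls become dense as $n$ grows, so the supports cannot be made disjoint by small conjugations. What we can arrange is commutation: we copy the $n$th term along the orbits of the group built at the earlier stages. This produces an infinite direct product inside $\Homeo(M)$, and a pigeonhole argument on the binary tree isolates its factors. A last commutator removes the extra copies.

Several ingredients are borrowed. The use of Baire category to obtain conjugating elements, of commutators to erase unwanted parts of a homeomorphism, and of covers by boundedly many families of small balls all come from \cite{RS, Rosendal, Mann}. Almost disjoint families were used for the small index property in \cite{DNT}, and binary trees for automatic continuity in \cite{KR}.

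\para{Structure of the paper}
\begin{itemize}
\item Section \ref{sec:conv} introduces separable convergences, which replace the target group.
\item Section \ref{sec:sparse} constructs groups of homeomorphisms with large centralizers.
\item Section \ref{sec:proof} proves Theorem \ref{thm:main}.
\item Section \ref{sec:cor} proves Corollaries \ref{cor:topology} and \ref{cor:orbits}.
\item Section \ref{sec:holder} proves Theorems \ref{thm:holder} and \ref{thm:linear}.
\end{itemize}

\section{Separable convergences}\label{sec:conv}

\subsection{Topological preliminaries}
We write $[a,b] = aba^{-1}b^{-1}$ and $\N = \{1,2,\ldots\}$. The \emph{support} of a homeomorphism, or of a group of homeomorphisms, is the closure of the set of points that it moves. We use two classical results, which are also stated in \cite[Section 2]{Mann}.

\begin{prop}[Edwards--Kirby \cite{EK}]\label{prop:EK}
Let $U_1, \ldots, U_l$ be an open cover of $M$. Every homeomorphism of $M$ sufficiently close to the identity is a product $f_1 \cdots f_l$ with $\supp(f_i) \subset U_i$.
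\end{prop}

\begin{prop}[Anderson \cite{Anderson}]\label{prop:anderson}
Every compactly supported homeomorphism of $\R^m$ is a commutator of two compactly supported homeomorphisms.
\end{prop}

We also recall from \cite{EK} that $\Homeo(M)$ is locally contractible, so that $\Homeo_0(M)$ is an open subgroup.

\subsection{Convergences}

\begin{defn}
A \emph{convergence} on a group $G$ is a subgroup $\cN \subset G^{\N}$ that contains all subsequences of its members. It is \emph{separable} if there is a second countable topology $\tau$ on the set $G$ such that
\[ g_n \to g \text{ in } \tau \quad \Longrightarrow \quad (g^{-1}g_n)_n \in \cN. \]
\end{defn}

The topology $\tau$ need not be Hausdorff or translation invariant. A separable convergence restricts to a separable convergence on any subgroup. The main example uses the standard countable family of subsets of a function space, as in \cite{Michael}.

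\begin{lem}\label{lem:action}
Let $G$ act on a second countable space $X$. Let $\cN_X$ be the set of sequences $(g_n)$ such that $g_nx_n \to x$ and $g_n^{-1}x_n \to x$ whenever $x_n \to x$ in $X$. Then $\cN_X$ is a separable convergence.
\end{lem}

\begin{proof}
It is immediate that $\cN_X$ is a subgroup. It is closed under subsequences, since missing terms $x_n$ can be filled in with $x$. Fix a countable base of $X$. Let $\tau_X$ be the topology generated by the sets
\[ \{g : gB \subset B'\} \quad \text{and} \quad \{g : g^{-1}B \subset B'\}, \]
where $B$ and $B'$ are basic. Suppose $g_n \to g$ in $\tau_X$ and $y_n \to y$ in $X$. Given a basic set $B' \ni gy$, choose a basic set $B \ni y$ with $gB \subset B'$. For large $n$ we have $g_nB \subset B'$ and $y_n \in B$. Thus $g_ny_n \to gy$, and in the same way $g_n^{-1}y_n \to g^{-1}y$. So if $x_n \to x$, both $g^{-1}g_nx_n$ and $g_n^{-1}gx_n$ tend to $x$.
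\end{proof}

All of our results follow from the next theorem, which is proved in Section \ref{sec:proof}.

\begin{thm}[Subsequence theorem]\label{thm:subseq}
Let $\cN$ be a separable convergence on $\Homeo_0(M)$. Then every sequence tending to the identity in the compact-open topology has a subsequence in $\cN$.
\end{thm}

We have two sources of sequences in $\cN$. The first is flexible, but specifies the terms only approximately.

\begin{lem}\label{lem:baire}
Let $\cN$ be a separable convergence on a Polish group $H$. There are subsets $E_1, E_2, \ldots$ of $H$ such that each closure $\overline{E_k}$ is a neighborhood of the identity, and every sequence $(w_k)$ with $w_k \in E_k$ belongs to $\cN$.
\end{lem}

\begin{proof}
Closures and Baire category refer to the Polish topology. Fix a countable base for $\tau$. By Baire's theorem, some $g \in H$ lies in no meager basic set. Let $A_1 \supset A_2 \supset \cdots$ be a $\tau$-neighborhood base at $g$, and set $E_k = A_k^{-1}A_k$. Since $A_k$ is not meager, $\overline{A_k}$ contains a nonempty open set $O$, and then $\overline{E_k} \supset O^{-1}O$. If $w_k = a_k^{-1}b_k$ with $a_k, b_k \in A_k$, then $a_k$ and $b_k$ tend to $g$ in $\tau$. Hence the sequence $w_k = (g^{-1}a_k)^{-1}(g^{-1}b_k)$ is in $\cN$.
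\end{proof}

The second source gives prescribed terms, provided that they lie in different factors of a direct product. It rests on the following form of the pigeonhole principle.

\begin{obs}\label{obs:pigeon}
Let $\cN$ be a separable convergence on $G$, and let $(h_\alpha)$ be any family in $G$ indexed by $\alpha \in \{0,1\}^{\N}$. Then there are $\alpha$ and $\alpha_j \neq \alpha$ with $\alpha_j \to \alpha$ and $(h_\alpha^{-1}h_{\alpha_j})_j \in \cN$.
\end{obs}

\begin{proof}
The pairs $(\alpha, h_\alpha)$ form an uncountable subspace of the second countable space $\{0,1\}^{\N} \times (G,\tau)$. One of them is therefore not isolated.
\end{proof}

\begin{lem}\label{lem:product}
Let $\cN$ be a separable convergence on $G$, and let $\Phi: \prod_{k \in \N} L_k \to G$ be a homomorphism from a full direct product of groups. For each $k$, let $c_k = [a_k,b_k]$ with $a_k, b_k \in L_k$. Then $(\Phi(c_k))_k$ has a subsequence in $\cN$.
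\end{lem}

\begin{proof}
For $S \subset \N$, let $a_S$ be the element with coordinate $a_k$ at each $k \in S$ and trivial coordinates elsewhere. Define $b_S$ in the same way.

Number the vertices of the infinite binary tree by $\N$, level by level, and let $S(\alpha)$ be the set of vertices on the branch $\alpha \in \{0,1\}^{\N}$. Observation \ref{obs:pigeon} gives branches $\alpha_j \to \alpha$, all different from $\alpha$, such that
\[ x_j = a_{S(\alpha)}^{-1}\, a_{S(\alpha_j)} \]
satisfies $(\Phi(x_j)) \in \cN$. Pass to a subsequence along which the level at which $\alpha_j$ leaves $\alpha$ is strictly increasing. Let $k_j$ be the first vertex of $\alpha_j$ not on $\alpha$. Every branch through $k_j$ leaves $\alpha$ at the same level as $\alpha_j$ does, so $k_j \notin S(\alpha_i)$ for $i \neq j$. Thus $x_j$ has coordinate $a_{k_j}$ at $k_j$, and trivial coordinate at every other $k_i$.

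Now put $T(\beta) = \{k_j : \beta(j) = 1\}$ for $\beta \in \{0,1\}^{\N}$. The same observation gives $\beta_i \to \beta$, all different from $\beta$, such that
\[ y_i = b_{T(\beta)}^{-1}\, b_{T(\beta_i)} \]
satisfies $(\Phi(y_i)) \in \cN$. Let $j(i)$ be the first place where $\beta_i$ and $\beta$ differ. After passing to a subsequence, $j(i)$ is strictly increasing and $\beta(j(i))$ is constant. Inverting the sequence $(y_i)$ if this constant is $1$, we may assume that $y_i$ has coordinate $b_{k_{j(i)}}$ at $k_{j(i)}$.

The coordinates of $y_i$ outside $\{k_1,k_2,\ldots\}$ are trivial. So at every coordinate other than $k_{j(i)}$, one of $x_{j(i)}$ and $y_i$ is trivial. It follows that $[x_{j(i)}, y_i] = c_{k_{j(i)}}$, and the image of this sequence is in $\cN$.
\end{proof}

\section{Sparse groups of homeomorphisms}\label{sec:sparse}

Let $\Omega = (0,1)^m$, and let $H$ be the Polish group of homeomorphisms of $[0,1]^m$ that fix the boundary pointwise. We look for subgroups of $H$ whose centralizers can act in a prescribed way on small balls placed almost anywhere.

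Call a family of sets \emph{null} if, for each $\epsilon > 0$, only finitely many of its members have diameter at least $\epsilon$. Suppose we have a null family of disjoint closed balls in $\Omega$, and a homeomorphism supported in each. Their product is an element of $H$, since the partial products and their inverses converge uniformly.

\begin{defn}
Let $\Lambda \subset H$ be a subgroup with support in $\Omega$. A point $p \in \Omega$ is \emph{regular} for $\Lambda$ if $\overline{\Lambda p}$ is countable and $p$ has an open neighborhood $V \subset \Omega$ such that
\begin{enumerate}
\item if $\lambda \in \Lambda$ and $\lambda V \cap V \neq \emptyset$, then $\lambda$ is the identity on $V$, and
\item the distinct sets $\lambda V$, $\lambda \in \Lambda$, form a null family.
\end{enumerate}
We call $V$ a \emph{regular neighborhood}. The group $\Lambda$ is \emph{sparse} if its regular points are dense.
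\end{defn}

Any smaller open neighborhood of $p$ is again regular. By (1), each orbit meets $V$ at most once, and the set $\lambda V$ determines the restriction $\lambda|_V$.

Subgroups of sparse groups are sparse, as are finite products of sparse groups with disjoint supports. Sparseness is also preserved when a group supported in an open set $O$ is conjugated by a homeomorphism $O \to O'$ of open subsets of $\Omega$, since that map is uniformly continuous near the support.

\begin{defn}
A \emph{packing} for $\Lambda$ is a finite collection of closed round balls $P_i$, each centered at a regular point $p_i$ and contained in a regular neighborhood of it, such that $\lambda P_i \cap P_j = \emptyset$ for all $\lambda \in \Lambda$ and $i \neq j$.
\end{defn}

\begin{lem}\label{lem:packing}
Let $p_1, \ldots, p_r$ be regular points in distinct orbits, and let $\delta > 0$. Any sufficiently small balls $P_i$ centered at the $p_i$ form a packing, with all translates $\lambda P_i$ of diameter less than $\delta$.
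\end{lem}

\begin{proof}
Let $V_i$ be a regular neighborhood of $p_i$. For $i \neq j$ the orbit $\Lambda p_i$ meets $V_j$ at most once and misses $p_j$, so it has positive distance from $p_j$. Decrease $\delta$ until these distances exceed $2\delta$. Only finitely many sets $\lambda V_i$ have diameter at least $\delta$, and they come from finitely many maps $\lambda|_{V_i}$. By continuity of these maps, all $\lambda P_i$ have diameter less than $\delta$ once $P_i$ is small. Then $\lambda P_i$ misses $P_j$ for $i \neq j$.
\end{proof}

Fix a packing for $\Lambda$, let $P = \bigcup_i P_i$, and let $L \subset H$ be a group supported in $\Int P$. Then $L$ preserves each $P_i$. Define $K$ to be the group of homeomorphisms that are the identity off $\Lambda P$, and on each translate $\lambda P_i$ agree with $\lambda l \lambda^{-1}$ for some $l \in L$ depending on the translate. This group is normalized by $\Lambda$. Using the same $l$ on every translate gives the \emph{diagonal homomorphism}
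\[ \Delta: L \to K, \qquad \Delta(l) = \lambda l \lambda^{-1} \text{ on } \lambda P_i. \]
It is well defined because $\lambda P_i$ determines $\lambda|_{P_i}$, and its image commutes with $\Lambda$.

\begin{lem}\label{lem:wreath}
If $\Lambda$ and $L$ are sparse, then so is $\Lambda K$.
\end{lem}

\begin{proof}
The support of $\Lambda K$ is contained in $\supp(\Lambda) \cup P$. The group $K$ is trivial on the $\Lambda$-invariant open set $\Omega - \overline{\Lambda P}$, so points of this set that are regular for $\Lambda$ are regular for $\Lambda K$. The set of regular points is invariant. It therefore remains to show that a point $q \in \Int P_i$ which is regular for $L$ is regular for $\Lambda K$.

Let $V \subset P_i$ be a regular neighborhood of $q$ for $L$. Each element of $\Lambda K$ agrees on $V$ with a product $\lambda l$, where $\lambda \in \Lambda$ and $l \in L$. If $\lambda l V$ meets $V$, then $\lambda P_i$ meets $P_i$, so $\lambda$ is the identity on $P_i$. Then $lV$ meets $V$, so $l$ is the identity on $V$. This proves (1).

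Only finitely many translates $\lambda P_i$ have diameter at least $\epsilon$. By uniform continuity of $\lambda|_{P_i}$, each contains only finitely many sets $\lambda lV$ of diameter at least $\epsilon$. This proves (2). Finally, as the translates of $P_i$ form a null family, the closure of the orbit of $q$ is contained in the countable set $\Lambda \overline{Lq} \cup \overline{\Lambda p_i}$.
\end{proof}

A \emph{sparse commutator} in an open set $O$ is an element $[a,b]$, where $\langle a,b \rangle$ is sparse and supported in $O$.

\begin{prop}\label{prop:four}
Let $O \subset \Omega$ be a finite union of disjoint open boxes. Every $f \in H$ supported in $O$ is a product of four sparse commutators in $O$.
\end{prop}

\begin{proof}
We first construct a nontrivial sparse commutator. On the double cone
\[ \Sigma = \{(x,y) \in \R \times \R^{m-1} : |x| + |y| < 1\}, \]
use coordinates $t \in \R$ and $|z| < 1$ given by $x = \tanh t$ and $y = (1-|x|)z$. Set
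\[ a(t,z) = (t + 1 - |z|,\, z). \]
The displacement of $a$ tends to $0$ at $\partial \Sigma$, so $a$ extends by the identity to a homeomorphism of $\R^m$. A small neighborhood of a point of $\Sigma$ has disjoint iterates, which converge to the two tips $(\pm 1,0)$. After rescaling $\overline{\Sigma}$ into $\Omega$, every point off $\partial \Sigma$ is thus regular for $\langle a \rangle$. Take a packing consisting of one ball in $\Sigma$, and let $b$ be a rescaled copy of $a$ supported in its interior. By Lemma \ref{lem:wreath} the group $\langle a,b \rangle$ is sparse, and $[a,b] \neq \id$.

To prove the proposition we may treat each box separately, so suppose $O$ is a box. By Proposition \ref{prop:anderson}, $f = [u,v]$ with $u$ and $v$ supported in $O$. The element $[a,b]$ moves some open ball off itself. Conjugating by a suitable homeomorphism $\Omega \to O$, we get a sparse commutator $c$ in $O$ that moves $\supp(u) \cup \supp(v)$ off itself. Then $cu^{-1}c^{-1}$ commutes with $u$ and $v$, so
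\[ f = [[u,c],v]. \]
The right side is a product of four conjugates of $c^{\pm 1}$, each of which is a sparse commutator in $O$.
\end{proof}

\section{The continuity theorem}\label{sec:proof}

A \emph{grid} is a subdivision of $\Omega$ into open boxes by finitely many hyperplanes, each orthogonal to a coordinate axis. Its \emph{mesh} is the largest diameter of a box. Identify each box $Q$ affinely with $(-1,1)^m$, and write $|y|_Q$ for the sup norm in these coordinates. A \emph{core} and a \emph{shell} of the grid are open sets of the forms
\[ \bigcup_Q \{y \in Q : |y|_Q < s\} \qquad \text{and} \qquad \bigcup_Q \{y \in Q : s < |y|_Q < t\} \]
respectively, where $0 < s < t < 1$.

The main step realizes a given sequence in $\cN$, up to errors supported in prescribed shells.

\begin{prop}\label{prop:shell}
Let $\cN$ be a separable convergence on $H$. Take a sequence of grids with mesh $\epsilon_n \to 0$, and for each $n$ a core $C_n$ and a shell $S_n$ of the $n$th grid, with $C_n \cap S_n = \emptyset$. Let $f_n \in H$ be supported in $C_n$. Then there are $n_1 < n_2 < \cdots$ and elements $r_k \in H$ supported in $S_{n_k}$ such that $(f_{n_k} r_k)_k \in \cN$.
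\end{prop}

\begin{proof}
Suppose first that $f_n = [a_n,b_n]$, where $L_n = \langle a_n,b_n \rangle$ is sparse and supported in $C_n$. Fix sets $E_k \subset H$ as in Lemma \ref{lem:baire}. We construct indices $n_k$, elements $w_k \in E_k$ and homomorphisms $\Phi_k: L_{n_k} \to H$ such that
\begin{enumerate}
\item[(a)] the group $\Lambda_k$ generated by the images of $\Phi_1, \ldots, \Phi_k$ is sparse,
\item[(b)] each $\Phi_k(l)$ commutes with $\Lambda_{k-1}$ and moves points by at most $2^{-k}$, and
\item[(c)] $w_k \Phi_k(f_{n_k}) w_k^{-1} = f_{n_k} r_k$, with $r_k$ supported in $S_{n_k}$.
\end{enumerate}
Let $\Lambda_0$ be trivial and $n_0 = 0$, and suppose that $\Lambda = \Lambda_{k-1}$ has been constructed. Choose $n = n_k > n_{k-1}$ so large that every element of $H$ moving points by at most $2\epsilon_n$ lies in the interior of $\overline{E_k}$.

\para{Step 1: Choosing orbits}
The orbit of a regular point is nowhere dense. We can therefore choose a regular point $p_Q$ in each box $Q$ of the $n$th grid, with no two in the same orbit. Let $F$ be the set of these points. A regular neighborhood of $p_Q$ meets $\Lambda F$ in a finite set, so $p_Q$ is isolated in $\overline{\Lambda F}$. Hence
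\[ Z = \overline{\Lambda F} - F \]
is a countable compact subset of $\Omega$.

\para{Step 2: Moving $Z$ into the shell}
Since $Z$ is countable, a generic small translation moves it off all hyperplanes of the grid. Let $v \in H$ agree with such a translation near $Z \cup F$, move points by at most $\epsilon_n$, and keep each $p_Q$ in $Q$.

Each set $v(Z) \cap Q$ is compact and misses $v(p_Q)$. In each box, first move $v(p_Q)$ to the center by a homeomorphism supported in $Q$. Then use a radial homeomorphism supported in $Q$ to push the image of $v(Z) \cap Q$ into $S_n$. Let $u_1$ be the composition of $v$ with these maps. It sends $p_Q$ to the center of $Q$, and $u_1(Z) \subset S_n$.

\para{Step 3: Choosing $w_k$}
Take $0 < \delta < 2^{-k}$ such that $u_1$ maps the closed $\delta$-neighborhood $Z_\delta$ of $Z$ into $S_n$. By Lemma \ref{lem:packing}, there is a packing by balls $P_Q$ centered at the $p_Q$, all of whose translates have diameter less than $\delta$. Let $P = \bigcup_Q P_Q$. A translate $\lambda P_Q \neq P_Q$ contains the point $\lambda p_Q \in Z$, so
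\begin{equation}\label{eq:copies}
\Lambda P - P \subset Z_\delta.
\end{equation}

The set $u_1(\Int P)$ contains a neighborhood of the center of each box. So there is a homeomorphism $u_2$, supported in $C_n$ and radial in each box, that expands this set over $\supp(L_n)$. The element $w = u_2u_1$ satisfies
\begin{equation}\label{eq:open}
w(Z_\delta) \subset S_n \qquad \text{and} \qquad w^{-1}(\supp(L_n)) \subset \Int P.
\end{equation}
It is the composition of $v$ with a map preserving every box, so it moves points by at most $2\epsilon_n$. The conditions \eqref{eq:open} are open in $H$. By the choice of $n$, they are satisfied by some $w_k \in E_k$.

\para{Step 4: Defining $\Phi_k$}
The group $w_k^{-1}L_nw_k$ is sparse and supported in $\Int P$. Let $\Delta$ be its diagonal homomorphism, and set
\[ \Phi_k(l) = \Delta(w_k^{-1} l w_k). \]
Lemma \ref{lem:wreath} gives (a). Property (b) holds because $\Phi_k(l)$ is diagonal and the translates of the $P_Q$ have diameter less than $\delta$. By \eqref{eq:copies}, $\Phi_k(l)$ is the product of $w_k^{-1}lw_k$ and an element supported in $Z_\delta$. With \eqref{eq:open} this gives (c), and completes the induction.

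\medskip
By (b), the images of the $\Phi_k$ commute with each other. For any choice of $l_k \in L_{n_k}$, the sequences
\[ \Phi_k(l_k) \cdots \Phi_1(l_1) \qquad \text{and} \qquad \Phi_k(l_k)^{-1} \cdots \Phi_1(l_1)^{-1} \]
are thus mutually inverse, and they are uniformly Cauchy. Taking limits defines a homomorphism $\prod_k L_{n_k} \to H$ extending all the $\Phi_k$. By Lemma \ref{lem:product}, a subsequence of $(\Phi_k(f_{n_k}))$ lies in $\cN$. Since $(w_k) \in \cN$, property (c) proves the proposition for sparse commutators.

In general, use Proposition \ref{prop:four} to write $f_n$ as a product of four sparse commutators in $C_n$. Apply the case just proved to the four sequences of factors in turn, passing to a further subsequence each time, and multiply the results. The errors are supported in $S_n$, so they commute with the factors and can be collected on the right.
\end{proof}

\begin{cor}\label{cor:grid}
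Let $\cN$ be a separable convergence on $H$, and take a sequence of grids with mesh tending to $0$. If $f_n$ is supported in the union of the open boxes of the $n$th grid, then $(f_n)$ has a subsequence in $\cN$.
\end{cor}

\begin{proof}
Choose a core $C_n \supset \supp(f_n)$ and two shells $S_n$ and $S_n'$, with all three sets disjoint. By Proposition \ref{prop:anderson}, $f_n = [g_n,h_n]$ with $g_n$ and $h_n$ supported in $C_n$. Apply Proposition \ref{prop:shell} to $g_n$ and $S_n$, and then, along the resulting subsequence, to $h_n$ and $S_n'$. Along a common subsequence we obtain members $(g_nr_n)$ and $(h_nr_n')$ of $\cN$, with $r_n$ supported in $S_n$ and $r_n'$ in $S_n'$. By disjointness of supports, $[g_nr_n, h_nr_n'] = f_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subseq}]
Cover $M$ by the interiors of $s$ embedded closed cubes. Each cube gives a copy of $H$ in $\Homeo(M)$, which lies in $\Homeo_0(M)$ by the Alexander trick. The convergence $\cN$ restricts to each copy.

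For each $k$, choose in each cube $m+1$ grids of mesh less than $1/k$, no two with a hyperplane in common. A point lies on at most $m$ of these hyperplanes, so it lies in an open box of one of the grids. The unions of open boxes, one for each grid, therefore form a cover of $M$ by $l = s(m+1)$ open sets. Note that $l$ does not depend on $k$.

Let $f_n \to \id$. By Proposition \ref{prop:EK}, there are $n_1 < n_2 < \cdots$ such that $f_{n_k} = f_{k,1} \cdots f_{k,l}$, where $f_{k,i}$ is supported in the $i$th set of the $k$th cover. Apply Corollary \ref{cor:grid} to the $l$ sequences $(f_{k,i})_k$ in turn. Along the final subsequence they all belong to $\cN$, and so does their product.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$ be $\Homeo_0(M)$ or $\Homeo(M)$, acting on a second countable space $X$. The product $G \times X$ is first countable. So if the action is not continuous, there are $g_n \to g$, $x_n \to x$ and a neighborhood of $gx$ containing none of the points $g_nx_n$. The elements $g^{-1}g_n$ tend to the identity, and lie in $\Homeo_0(M)$ for large $n$. By Lemma \ref{lem:action} and Theorem \ref{thm:subseq}, a subsequence belongs to $\cN_X$. Along it $g^{-1}g_nx_n \to x$, so $g_nx_n \to gx$, a contradiction.
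\end{proof}

\section{Application: invariant topologies and finite dimensional orbits}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:topology}]
Let $X$ be the set $\Homeo(M)$ with the given topology. Left translation is an action on $X$, and it is continuous by Theorem \ref{thm:main}. The orbit map of the identity element is the identity map $\Homeo(M) \to X$, which is therefore continuous. Effros' theorem \cite{Effros} says that the orbit maps of a continuous, transitive action of a Polish group on a Polish space are open. This gives the second statement.
\end{proof}

For the second corollary we use the following result. For a finite set $F \subset M$, write $\Stab(F)$ for its setwise stabilizer in $\Homeo_0(M)$, and $\Stab(F)_0$ for the identity component of this group.

\begin{thm}[Chen--Mann {\cite[Section 2]{CM}}]\label{thm:CM}
Let $M$ be connected and let $A \subset \Homeo_0(M)$ be a closed subgroup. Suppose that, for some $d$, no embedded closed $d$-disc in $\Homeo_0(M)$ projects injectively to $\Homeo_0(M)/A$. Then $\Stab(F)_0 \subset A \subset \Stab(F)$ for some finite set $F$, and $\Homeo_0(M)/A$ is a cover of $\Conf_{|F|}(M)$.
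\end{thm}

\begin{proof}[Proof of Corollary \ref{cor:orbits}]
Let $A$ be the stabilizer of a point of $X$. By Theorem \ref{thm:main}, $A$ is closed and the orbit map $\Homeo_0(M)/A \to X$ is a continuous injection. A continuous injection of a closed $d$-disc into $X$ is an embedding, which forces $d \leq \dim X$. Thus Theorem \ref{thm:CM} applies. If $F$ is empty, the orbit is a point. Otherwise it contains a disc of dimension $|F| \dim M$.
\end{proof}

\section{Application: nonsmoothing in infinite dimensions}\label{sec:holder}

Fix an action as in Theorem \ref{thm:holder} and a point $x \in X$. We may truncate the metric $d$ so that $d \leq 1$. For $q \in \N$, say that $g$ is \emph{$q$-controlled} on a set $B$ if
\[ d(gy,gz) \leq q\, d(y,z)^{1/q} \quad \text{for all } y,z \in B. \]
This condition weakens as $q$ grows. Where the domains match, a composition of a $q$-controlled map and a $q'$-controlled map is $qq'$-controlled. By hypothesis, each group element is controlled near each point. We first make the control uniform.

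\begin{lem}\label{lem:uniform}
There are $q \in \N$, a neighborhood $B$ of $x$ and a neighborhood $\mathcal{V}$ of the identity in $\Homeo_0(M)$ such that every $g \in \mathcal{V}$ is $q$-controlled on $B$.
\end{lem}

\begin{proof}
Let $\cN$ consist of those $(g_n) \in \cN_X$ for which there are $q$ and a neighborhood of $x$ on which $g_n$ and $g_n^{-1}$ are $q$-controlled for all large $n$. If $(h_n) \in \cN_X$ and $B$ is a neighborhood of $x$, then some neighborhood of $x$ is mapped into $B$ by $h_n$ for all large $n$. It follows that $\cN$ is closed under products, and so it is a convergence.

To see that it is separable, refine $\tau_X$ by adding the countably many sets
\[ \{g : g \text{ is $q$-controlled on } B\} \quad \text{and} \quad \{g : g^{-1} \text{ is $q$-controlled on } B\}, \]
with $B$ basic. Let $g_n \to g$ in this topology. Choose basic sets $B \ni x$ and $B' \supset gB$, and $q$, such that $g$ is $q$-controlled on $B$ and $g^{-1}$ is $q$-controlled on $B'$. For large $n$, these three conditions hold with $g_n$ in place of $g$. Then $g^{-1}g_n$ and $g_n^{-1}g$ are $q^2$-controlled on $B$, so $(g^{-1}g_n) \in \cN$.

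If the lemma were false, there would be $f_n \to \id$ with $f_n$ not $n$-controlled on the ball of radius $1/n$ about $x$. No subsequence of $(f_n)$ would lie in $\cN$, contrary to Theorem \ref{thm:subseq}.
\end{proof}

Reflexivity enters through the following lemma of Kalton, whose short proof we recall. Let $[\N]^k$ be the set of increasing $k$-tuples. Two tuples $\mathbf a, \mathbf b$ \emph{interlace} if $a_1 < b_1 < a_2 < \cdots < a_k < b_k$.

\begin{lem}[Kalton \cite{Kalton}]\label{lem:kalton}
Let $E$ be a reflexive Banach space, and let $\phi: [\N]^k \to E$ be a bounded map with $\|\phi(\mathbf a) - \phi(\mathbf b)\| \leq \eta$ for all interlacing $\mathbf a, \mathbf b$, where $\eta > 0$. Then there are $\mathbf a, \mathbf b$ with $a_k < b_1$ and $\|\phi(\mathbf a) - \phi(\mathbf b)\| \leq 4\eta$.
\end{lem}

\begin{proof}
All limits are along a fixed nonprincipal ultrafilter. Let $z = \lim_{a_1} \cdots \lim_{a_k} \phi(\mathbf a)$ in the weak topology. Choose functionals $\psi(\mathbf a)$ of norm at most $1$ such that $\langle \psi(\mathbf a), \phi(\mathbf a) - z \rangle = \|\phi(\mathbf a) - z\|$. For interlacing $\mathbf a, \mathbf b$ we have
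\[ \|\phi(\mathbf a) - z\| \leq \eta + |\langle \psi(\mathbf a), \phi(\mathbf b) - z \rangle|. \]
Apply $\lim_{a_1} \lim_{b_1} \cdots \lim_{a_k} \lim_{b_k}$. Each limit involves only one argument of the pairing, and passes inside it as a weak limit. The second argument ends at $0$, so $\lim_{a_1} \cdots \lim_{a_k} \|\phi(\mathbf a) - z\| \leq \eta$. Hence there are tuples with arbitrarily large first entry whose images are within $2\eta$ of $z$. Two of them give the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Take $q$, $B$ and $\mathcal{V}$ from Lemma \ref{lem:uniform}. Shrink $B$ so that it has a bounded uniform embedding $\iota$ into a reflexive space. By Theorem \ref{thm:main}, we may shrink $\mathcal{V}$ so that $\mathcal{V}x \subset B$. Let $D \cong \R^m$ be an open ball in $M$, small enough that the group $G_D$ of homeomorphisms supported in $D$ is contained in $\mathcal{V}$. By Proposition \ref{prop:EK}, the groups $G_D$ generate $\Homeo_0(M)$. As $x$ was arbitrary, it is enough to prove the following.

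\begin{claim}
The group $G_D$ fixes $x$.
\end{claim}

For $g \in G_D$, let $N(g) = \sup_{h \in G_D} d(hgx,hx)$. This function is symmetric and subadditive. Since $N(g^{-1}g') = \sup_{h \in G_D} d(hg'x,hgx)$, we have
\begin{equation}\label{eq:N}
d(gx,g'x) \leq N(g^{-1}g') \leq q\, d(gx,g'x)^{1/q}.
\end{equation}
In particular, Theorem \ref{thm:main} shows that $N(g) \to 0$ as $g \to \id$.

Let $f \in G_D$, and choose coordinates on $D$ in which $f$ is supported in the unit ball. Fix $k$, and let $t_i = 2i/(k+1)$ for $0 \leq i \leq k+1$. For $\mathbf a \in [\N]^k$, choose a radial homeomorphism $g_{\mathbf a}$, supported in the closed ball of radius $2$, that takes the sphere of radius $t_i$ to the sphere of radius $2 - 1/a_i$ for $1 \leq i \leq k$.

If $\mathbf a$ and $\mathbf b$ interlace, then $g_{\mathbf a}^{-1}g_{\mathbf b}$ takes the radius $t_i$ into $(t_i,t_{i+1})$ for $1 \leq i \leq k$. It therefore moves points by at most $4/(k+1)$. By \eqref{eq:N} and uniform continuity of $\iota$, the map $\phi(\mathbf a) = \iota(g_{\mathbf a}x)$ satisfies the hypothesis of Lemma \ref{lem:kalton} with a constant $\eta_k \to 0$.

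Take the pair $\mathbf a, \mathbf b$ given by that lemma, and set $w_k = g_{\mathbf a}^{-1}g_{\mathbf b}$. By uniform continuity of $\iota^{-1}$ and \eqref{eq:N}, we have $N(w_k) \to 0$. Since $a_k < b_1$, the image under $w_k$ of the ball of radius $t_1$ contains the ball of radius $t_k \geq 1$. So $w_k^{-1}fw_k$ is supported in the ball of radius $2/(k+1)$, and tends to the identity. Thus
\[ d(fx,x) \leq N(f) \leq 2N(w_k) + N(w_k^{-1}fw_k) \longrightarrow 0. \]
This proves the claim and the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Bounded operators are Lipschitz, so the first statement is Theorem \ref{thm:holder} with $X = E$. For the second, choose a continuous Riemannian metric on the Hilbert manifold. Its distance function, truncated at $1$, is locally bi-Lipschitz equivalent to the norm distance in charts. Hence $C^1$ diffeomorphisms are locally Lipschitz, and Theorem \ref{thm:holder} applies again.
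\end{proof}

\end{document}
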